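\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\CCC{{\mathcal C}}
\def\DDD{{\mathcal D}}
\def\EEE{{\mathcal E}}
\def\KKK{{\mathcal K}}
\def\MMM{{\mathcal M}}
\def\NNN{{\mathcal N}}
\def\OOO{{\mathcal O}}
\def\QQQ{{\mathcal Q}}
\def\VVV{{\mathcal V}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}

\title[On 2-Fano complete intersections in toric varieties]%
{On 2-Fano complete intersections \\ in toric varieties}
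\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to deformation, the Fano toric complete
intersections with positive second Chern character.
All of them have Picard number one.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{2-Fano manifold} is a smooth complex Fano variety $X$
of dimension at least two whose second Chern character
$\ch_2(X)$ has positive degree on every surface in~$X$.
De Jong and Starr~\cite{dJS} introduced these varieties
in their study of rational surfaces on Fano manifolds.
The basic examples are the smooth complete intersections
of degrees $d_1, \ldots, d_c$ in $\PP_N$ with
$d_1^2 + \ldots + d_c^2 \le N$.
Further ones occur among weighted complete intersections,
rational homogeneous spaces and linear sections of the
latter~\cite{AC1,ABC1}, and those of dimension $n$ and
index at least $n-2$ are classified in~\cite{AC2}.
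In all known examples the Picard number equals one,
and Araujo and Castravet asked whether this is always
so~\cite{AC2}.

We answer the question for a class that is one of the main
sources of Fano manifolds of higher Picard number.
Let $Z$ be a smooth projective toric variety and let
$M_1, \ldots, M_s$ be nef divisors on $Z$ such that
$$
A \ := \ -K_Z - M_1 - \ldots - M_s
$$
is ample.
If the common zero scheme $X \subseteq Z$ of sections
$f_j \in H^0(Z,M_j)$ is smooth of codimension $s$,
then it is a Fano manifold with $-K_X = A \vert_X$,
called a \emph{Fano toric complete intersection}.
These varieties are the subject of~\cite{CKP},
and Givental's mirror theorem~\cite{Gi} applies to them.
We impose no bound on the dimension, the codimension
or the Picard number, and the sections $f_j$ need not be general.

\begin{theorem}
\label{thm:main}
For a Fano toric complete intersection $X$ of dimension at
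least two, the following statements are equivalent.
\begin{enumerate}
\item
$X$ is a 2-Fano manifold.
\item
$X$ is deformation equivalent to a smooth complete intersection
in some $\PP_N$ whose degrees satisfy
$d_1^2 + \ldots + d_c^2 \le N$.
\end{enumerate}
In particular, every Fano toric complete intersection of
Picard number at least two contains a surface $S$ with
$\ch_2(X) \cdot S \le 0$.
\end{theorem}

We relate the theorem to earlier work and indicate its limits.

\begin{remark}
The special case $s = 0$ is the conjecture that the projective
spaces are the only toric 2-Fano manifolds.
Sano, Sato and Suyama~\cite{SSS} verified it up to
dimension eight.
The work closest to ours is~\cite{ABC2}.
There, a toric manifold is studied through an open subset
fibered in projective spaces $\PP_m$, and the conjecture is
confirmed when the least possible $m$ is one or at least
$\dim(Z)-2$.
We start from the same fibration.
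For $s > 0$, however, $X$ contains in general no torus invariant
surface, and the surfaces on which to test $\ch_2(X)$ have to be
found by other means.
\end{remark}

\begin{remark}
By Theorem~\ref{thm:main} and the Kobayashi--Ochiai theorem,
a 2-Fano toric complete intersection of dimension at most five
is a projective space or a quadric.
This applies for instance to the several hundred families
of fourfolds found by Coates, Kasprzyk and Prince~\cite{CKP}.
\end{remark}

\begin{remark}
We do not settle the question of Araujo and Castravet for
arbitrary Fano manifolds.
Our proof uses that $Z$ is smooth and that the $M_j$ are nef.
Note that there are singular toric varieties of Picard number
at least two for which the analogue of $\ch_2$ is
positive~\cite{SS}.
Moreover, products of projective spaces show that the inequality
$\ch_2(X) \cdot S \le 0$ in Theorem~\ref{thm:main} cannot be
made strict.
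\end{remark}

The main step is Proposition~\ref{prop:lines}.
It concerns families of lines on $X$ lying over a fixed
rational curve in the base of the fibration, and says that
a family of least degree sweeps out a surface of non-positive
$\ch_2(X)$-degree.
The underlying principle, that a section of least degree
cannot move with a point fixed, is Mori's bend and
break~\cite{Mo} in the relative form used by Koll\'ar,
Miyaoka and Mori~\cite{KMM}.
The link between $\ch_2(X)$ and deformations of families of
rational curves goes back to~\cite{dJS,AC1}.
The difficulty here is that the lines break over the boundary
of the base.
Section~\ref{sec:ruled} provides three estimates that hold
however they break.

\tableofcontents

\section{The ambient toric variety}
\label{sec:ambient}

We fix the notation and describe the fibration on which the
proof is based.
The ground field is $\CC$.
We use freely that a nef divisor on a smooth projective toric
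variety is base point free, and that a divisor of positive degree
on all invariant curves is ample; see~\cite{CLS}.

\begin{setting}
\label{set:main}
Let $Z$ be a smooth projective toric variety.
Denote by $v_0, \ldots, v_r$ the primitive ray generators
of its fan, by $D_0, \ldots, D_r$ the invariant prime divisors
and by $x_0, \ldots, x_r$ the Cox coordinates.
Let $M_1, \ldots, M_s$ be nef divisors on~$Z$,
take $f_j \in H^0(Z,M_j)$ and let $X \subseteq Z$ be the
zero scheme of $f = (f_1, \ldots, f_s)$. Set
$$
A \ := \ \sum_{i=0}^r D_i - \sum_{j=1}^s M_j,
\qquad\qquad
\gamma \ := \ \sum_{i=0}^r D_i^2 - \sum_{j=1}^s M_j^2 .
$$
\end{setting}

\begin{remark}
\label{rem:chern}
Assume that $X$ is smooth of codimension $s$.
Then the Euler sequence of $Z$ and the normal bundle sequence give
$$
-K_X \ = \ A \vert_X,
\qquad\qquad
2\ch_2(X) \ = \ \gamma \vert_X .
$$
If moreover $A$ is ample, then by Kodaira vanishing no term of
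the Koszul resolution of $\OOO_X$ has higher cohomology.
Thus $H^0(X,\OOO_X) = \CC$, and $X$ is connected.
\end{remark}

\begin{lemma}
\label{lem:general}
In Setting~\ref{set:main}, let $A$ be ample.
If one choice of $f$ defines a 2-Fano manifold of
codimension $s$, then so does a very general choice,
and the two manifolds are deformation equivalent.
\end{lemma}

\begin{proof}
The $f$ with smooth zero scheme of codimension $s$
form a non-empty open subset of a vector space,
which gives the deformation equivalence.
The Hilbert scheme of $Z$ has countably many components
parametrizing two-dimensional subschemes $S$ with
$\gamma \cdot [S] \le 0$.
Each of them is projective, so the $f$ vanishing on one of
its members form a closed set.
None of these closed sets contains the given $f$.
\end{proof}

A \emph{primitive collection} is a set of ray generators that
does not span a cone of the fan, whereas each proper subset does.
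By~\cite[Prop.~3.2]{Ba}, every smooth projective toric variety
of positive dimension has a primitive collection with sum zero.
It leads to the following fibration; compare~\cite{CFH}.

\begin{construction}
\label{constr:fibration}
In Setting~\ref{set:main}, number the rays in such a way that
$\{v_0, \ldots, v_m\}$ is a primitive collection with
$v_0 + \ldots + v_m = 0$.
Then $x_0, \ldots, x_m$ have no common zero on $Z$.
Choose a maximal cone containing $v_1, \ldots, v_m$
and normalize to one all $x_i$ such that $i > m$ and
$v_i$ is not in this cone.
This gives an isomorphism
$$
U \ := \ Z \setminus (D_{m+1} \cup \ldots \cup D_r)
\ \cong \ \PP_m \times \TT
$$
with a torus $\TT$, where $x_0, \ldots, x_m$ become the
homogeneous coordinates of $\PP_m$.
The class $\lambda$ of a line in a fiber $\PP_m \times \{y\}$
satisfies $D_i \cdot \lambda = 1$ for $i \le m$ and
$D_i \cdot \lambda = 0$ for $i > m$.
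Set $d_j := M_j \cdot \lambda$ and number the equations such that
$$
d_1, \ldots, d_c \ > \ 0,
\qquad\qquad
d_{c+1} \ = \ \ldots \ = \ d_s \ = \ 0 .
$$
The normalization identifies $\OOO_U(D_i)$ with $\OOO(1)$
for $i \le m$ and $\OOO_U(M_j)$ with $\OOO(d_j)$.
Each $f_j$ is homogeneous of degree $d_j$ in $x_0, \ldots, x_m$.
In particular, $f_{c+1}, \ldots, f_s$ do not involve these
variables and define a closed subset $Y_0 \subseteq \TT$.
Finally,
$$
A \cdot \lambda \ = \ m + 1 - d_1 - \ldots - d_c .
$$
\end{construction}

In general, $U \to \TT$ does not extend to a $\PP_m$-bundle
structure on $Z$.
It does when $\lambda$ has degree one for an ample divisor;
this is a case of Casagrande's results on contractible
classes~\cite{Ca}, and we include the short argument.
We write $\PP(E)$ for the bundle of one-dimensional subspaces
of a vector bundle $E$, and $\xi$ for the class of
$\OOO_{\PP(E)}(1)$.
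Classes on the base are identified with their pullbacks.

\begin{proposition}
\label{prop:bundle}
In Construction~\ref{constr:fibration}, let $A$ be ample
with $A \cdot \lambda = 1$.
\begin{enumerate}
\item
The map $U \to \TT$ extends to a projective bundle
$Z = \PP(E) \to B$ over a smooth projective toric variety,
where $E = \OOO_B(a_0) \oplus \ldots \oplus \OOO_B(a_m)$
and $D_i = \xi + a_i$ for $i \le m$.
\item
If $d_j = 0$, then $M_j$ is a nef class on $B$.
If $d_j = 1$, then $M_j = \xi + b_j$, where $b_j - a_i$ is a
nef class on $B$ for $i = 0, \ldots, m$.
\item
The class $A_B := -K_B - M_{c+1} - \ldots - M_s$ is ample on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show~(i).
Integral curve classes $\beta$ correspond to integral relations
$\sum (D_i \cdot \beta) v_i = 0$.
Suppose that $\beta \ne 0$ and that the $v_i$ with
$D_i \cdot \beta < 0$ lie in a common maximal cone $\tau$.
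Being ample, $A$ is linearly equivalent to
$\sum_{v_i \notin \tau} e_i D_i$ with all $e_i > 0$.
As the generators of $\tau$ are linearly independent,
we obtain $A \cdot \beta \ge 1$.

Assume that a primitive collection $Q$ meets
$P := \{v_0, \ldots, v_m\}$ and differs from it.
Writing the sum over $Q$ as a non-negative combination of the
generators of a cone gives a class $\beta$ with
$D_i \cdot \beta = 1$ for $v_i \in Q$ and
$D_i \cdot \beta \le 0$ otherwise; see~\cite[Prop.~3.1]{Ba}.
The class $\lambda - \beta$ is non-zero and has negative
coefficients only on $Q \setminus P$, which spans a cone.
Thus the above observation applies to $\beta$ and to
$\lambda - \beta$.
It gives $A \cdot \lambda \ge 2$, a contradiction.
So $P$ is disjoint from all other primitive collections,
and this is Batyrev's criterion~\cite[Prop.~4.1]{Ba} for~(i).

For~(ii) and~(iii), let $B_i \subseteq Z$ be the section given by
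the summand $\OOO_B(a_i)$.
Then $\xi$ restricts to $-a_i$ on $B_i$, and restricting
$M_j$ to $B_i$ yields~(ii).
Given a curve in $B$, choose $i$ such that $a_i$ has maximal
degree on it and let $C \subseteq B_i$ be its lift.
Then $D_k \cdot C \le 0$ for $k = 0, \ldots, m$,
and~(iii) follows from
$$
A_B \cdot C
\ = \
A \cdot C + \sum_{j=1}^c M_j \cdot C - \sum_{k=0}^m D_k \cdot C
\ > \ 0 .
$$
\end{proof}

\section{Ruled surfaces}
\label{sec:ruled}

Throughout this section, $S$ is a smooth projective surface and
$\pi \colon S \to \PP_1$ is a morphism with general fiber
$F \cong \PP_1$.
The special fibers may be reducible or non-reduced.
We bound the direct images of line bundles on $S$ in terms of
self-intersection numbers.

\begin{lemma}
\label{lem:lower}
Let $L$ be a line bundle on $S$ with $L \cdot F = 1$.
Then the rank two bundle $\pi_*L$ satisfies
$\deg(\pi_*L) \ge L^2$.
\end{lemma}

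\begin{proof}
The surface $S$ arises from a $\PP_1$-bundle over $\PP_1$ by
successively blowing up points.
Write $L = L' - \sum e_kE_k$, where $L'$ is pulled back from
the bundle and the $E_k$ are the total transforms of the
exceptional curves.
As $L'$ has fiber degree one, its arithmetic genus is zero.
The $e_k$ are integers, and hence
$$
L \cdot (L + K_S)
\ = \
-2 - \sum_k e_k(e_k-1)
\ \le \
-2 .
$$
Riemann--Roch gives $\chi(L) \ge L^2 + 2$.
Since $R^1\pi_*L$ is a torsion sheaf, we conclude
$\deg(\pi_*L) + 2 = \chi(\pi_*L) \ge \chi(L) \ge L^2+2$.
\end{proof}

\begin{lemma}
\label{lem:upper}
Let $M$ be a base point free divisor on $S$ with $M \cdot F > 0$.
Then we have $h^0(S,M-F) \le M^2$.
\end{lemma}

\begin{proof}
If $M^2 = 0$, then $M \cdot (M-F) < 0$ and $M-F$ has no
non-zero section.
If $M^2 > 0$, then a general $C \in \vert M \vert$ is a smooth
irreducible curve.
Because of $H^0(S,-F) = 0$, the sections of $M-F$ inject into
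those of its restriction to $C$.
This restriction has degree at most $M^2-1$, and so its
space of sections has dimension at most $M^2$.
\end{proof}

The third estimate will account for the reparametrizations of
a family of lines.

\begin{lemma}
\label{lem:reparam}
Let $L_0, \ldots, L_m$ be line bundles on $S$ of fiber degree one,
identified with each other over a dense open subset of $\PP_1$,
and let $W$ be the common generic fiber of the $\pi_*L_i$.
Let $x_i \in H^0(S,L_i)$ be sections without common zero on $S$.
Consider the subbundle
$$
\KKK \ \subseteq \ \VVV \ := \ \pi_*L_0 \oplus \ldots \oplus \pi_*L_m
$$
with generic fiber
$\{(\varphi(x_0), \ldots, \varphi(x_m)); \ \varphi \in \End(W)\}$.
Then $\deg(\KKK) \le 0$.
\end{lemma}

\begin{proof}
The $x_i$ span the two-dimensional $\CC(t)$-vector space $W$.
Thus the generic fiber of $\KKK$ is isomorphic to $\End(W)$,
and the determinant is a non-degenerate quadratic form on it.
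We claim that $\det(\varphi)$ is regular at $p \in \PP_1$
whenever $\varphi$ defines a section of $\KKK$ near $p$.
The latter means that each $\varphi(x_i)$ is a regular section
of $L_i$ along $\pi^{-1}(p)$.

Suppose that $\det(\varphi)$ has a pole at $p$.
Then there are points $t_k \ne p$ converging to~$p$ and
eigenvalues $\alpha_k$ of $\varphi(t_k)$ with
$\vert \alpha_k \vert \to \infty$.
The endomorphism $1 - \alpha_k^{-1}\varphi(t_k)$ has rank at
most one.
Consequently, the linear forms
$$
x_0 - \alpha_k^{-1}\varphi(x_0),
\quad \ldots, \quad
x_m - \alpha_k^{-1}\varphi(x_m)
$$
on $\pi^{-1}(t_k) \cong \PP_1$ have a common zero $q_k$.
An accumulation point of the $q_k$ lies on $\pi^{-1}(p)$
and is a common zero of $x_0, \ldots, x_m$.
This contradiction proves the claim.
So the determinant defines a generically bijective map
$\KKK \to \KKK^*$, which implies $\deg(\KKK) \le -\deg(\KKK)$.
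\end{proof}

\section{Families of lines}
\label{sec:lines}

In this section we produce surfaces of non-positive
$\gamma$-degree from lines in the fibers of $U \to \TT$.
Neither smoothness of $X$ nor ampleness of $A$ is needed.

We work in the situation of Construction~\ref{constr:fibration}.
Let $\Gr$ be the Grassmannian of lines in $\PP_m$, regarded as
the variety of two-dimensional quotients of $\CC^{m+1}$,
and let $\QQQ$ be its universal quotient bundle.
Fix a non-constant rational map $y \colon \PP_1 \dashrightarrow Y_0$.
A \emph{family of lines over $y$} is a rational map
$\ell \colon \PP_1 \dashrightarrow \Gr$ such that
$\ell(t) \times \{y(t)\}$ is contained in $X$ for general $t$.

\begin{proposition}
\label{prop:lines}
If there is a family of lines over $y$, then there is also one
that sweeps out a surface $S' \subseteq X$ with
$\gamma \cdot S' \le 0$.
\end{proposition}

Embed $Z$ into a projective space and let $\CCC$ be the Chow
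variety of one-cycles on~$Z$ having the same degree as $\lambda$.
Fix an ample line bundle $H$ on $\CCC$.
For a family of lines $\ell$ over $y$, the assignment
$t \mapsto [\ell(t) \times \{y(t)\}]$ extends to a morphism
$\kappa_\ell \colon \PP_1 \to \CCC$.
The \emph{height} of $\ell$ is the non-negative integer
$\deg(\kappa_\ell^*H)$.

\begin{lemma}
\label{lem:rigid}
Let $t_0 \in \PP_1$.
Among the families of lines $\ell$ over $y$ of least height,
only finitely many share any given value $\kappa_\ell(t_0)$.
\end{lemma}

\begin{proof}
Let $\MMM \subseteq \PP_1 \times \CCC$ be the closure of the set
of pairs consisting of a point~$t$ where $y$ is defined and a
line in $X \cap (\PP_m \times \{y(t)\})$.
The families of lines over $y$ correspond to the sections of
$\MMM \to \PP_1$.
A limit cycle of sections of least height is the sum of a section
and an effective cycle contained in fibers.
The latter is zero, because $H$ is ample on the fibers and the
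height cannot drop.
So the sections of least height are parametrized by a complete
scheme.
If $T$ is a complete irreducible curve in this scheme along which
the value at $t_0$ is constant, then the evaluation map
$T \times \PP_1 \to \MMM$ contracts $T \times \{t_0\}$.
By the rigidity lemma it contracts every $T \times \{t\}$,
which is absurd.
\end{proof}

The task is now to deform a family of lines without changing
its height.
For this we replace $\PP_1 \times \Gr$ by a manifold adapted to
the way in which the given family degenerates in $Z$.

\begin{construction}
\label{constr:model}
Let $\ell$ be a family of lines over $y$.
Choose a finite set $\Sigma \subseteq \PP_1$ outside of which
$y$ is defined.
Over $\PP_1 \setminus \Sigma$, the lines $\ell(t)$ form a
$\PP_1$-bundle mapping to $X$.
Complete it to a smooth projective surface $S$ with morphisms
$$
\pi \colon S \ \to \ \PP_1,
\qquad\qquad
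g \colon S \ \to \ X .
$$
Set $L_i := g^*\OOO_Z(D_i)$ and write again $x_i$ for the section
$g^*x_i$ of $L_i$.
Then $L_0, \ldots, L_m$ and $x = (x_0, \ldots, x_m)$ are as in
Lemma~\ref{lem:reparam}.
With $\KKK \subseteq \VVV$ from there, define vector bundles
on $\PP_1$ by
$$
\NNN \ := \ \VVV / \KKK,
\qquad\qquad
\EEE_0 \ := \ \bigoplus_{j=1}^c \pi_* g^* \OOO_Z(M_j) .
$$
We construct a complex manifold $G$ over $\PP_1$, a map
$\kappa \colon G \to \CCC$ and a vector bundle $\EEE$ on $G$
with a section $e$.

\medskip
\noindent
\emph{The manifold.}
For $t \notin \Sigma$, set $W_t := H^0(\ell(t),\OOO(1))$.
Then $\VVV_t = W_t^{m+1}$, and every tuple in $\VVV_t$ that spans
$W_t$ presents $W_t$ as a quotient of $\CC^{m+1}$.
This defines a submersion $\theta_t$ from the set of spanning tuples
to $\Gr$.
It sends $x(t)$ to $\ell(t)$, and the kernel of its differential at
$x(t)$ is $\KKK_t$.

Around each $p \in \Sigma$ choose a coordinate disc
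$\{\vert \tau \vert < 3\}$, these discs being pairwise disjoint.
Over the disc, choose a holomorphic subbundle
$\NNN_p \subseteq \VVV$ complementary to $\KKK$.
Over the annulus $\{1 \le \vert \tau \vert \le 2\}$, the map
$$
(t,w) \ \mapsto \ (t, \, \theta_t(x(t)+w))
$$
identifies a neighbourhood of the zero section of $\NNN_p$ with
a neighbourhood of the graph of $\ell$ in $\PP_1 \times \Gr$.
Take small neighbourhoods $G_p$ of the zero sections
over the discs $\{\vert \tau \vert < 2\}$ and a small neighbourhood
$G'$ of the graph over the complement of the discs
$\{\vert \tau \vert \le 1\}$.
Gluing them by the above maps and shrinking, we obtain a complex
manifold $G$ with a submersion onto $\PP_1$.
The zero sections and the graph fit together to a section
$\sigma \colon \PP_1 \to G$ with normal bundle~$\NNN$.

\medskip
\noindent
\emph{The map.}
Sections of $L_0, \ldots, L_r$ define a map to $Z$ as soon as, at
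each point, those that vanish belong to rays of a common
cone~\cite{Cox}.
This condition is open and $\pi$ is proper.
Thus, for $G_p$ small enough, the sections
$$
x_0 + w_0, \ \ldots, \ x_m + w_m, \ x_{m+1}, \ \ldots, \ x_r
$$
define a holomorphic map $G_p \times_{\PP_1} S \to Z$.
Pushing forward the fibers of the flat family
$G_p \times_{\PP_1} S \to G_p$ gives a holomorphic map
$G_p \to \CCC$.
For $t \ne p$, it sends $(t,w)$ to the line
$\theta_t(x(t)+w) \times \{y(t)\}$.
So it glues with the obvious map on $G'$.
We obtain a holomorphic map $\kappa \colon G \to \CCC$ with
$\kappa \circ \sigma = \kappa_\ell$.

\medskip
\noindent
\emph{The equations.}
On $G_p$, let $\EEE$ be the pullback of $\EEE_0$, with the
holomorphic section
$$
e(t,w)
\ := \
\bigl(f_j(x_0+w_0, \ldots, x_m+w_m, x_{m+1}, \ldots, x_r)\bigr)_{j=1,\ldots,c}.
$$
On $G'$, let $\EEE$ be
$\Sym^{d_1}\QQQ \oplus \ldots \oplus \Sym^{d_c}\QQQ$,
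and let $e$ be given by restricting $f_1, \ldots, f_c$ to the lines
in $\PP_m \times \{y(t)\}$.
For $t \notin \Sigma$, the fiber of $\EEE_0$ is
$\bigoplus_j \Sym^{d_j} W_t$, and the tuple $x(t)+w$ identifies $W_t$
with the fiber of $\QQQ$ at $\theta_t(x(t)+w)$.
These identifications glue the bundles as well as their sections,
and we have $\sigma^*\EEE = \EEE_0$.
At a point of $G$ lying over $\PP_1 \setminus \Sigma$,
the section $e$ vanishes if and only if the associated line is
contained in $X$.
\end{construction}

We will use that the deformations of a compact submanifold $C$ of a
complex manifold are parametrized by the zero set of a holomorphic map
from a neighbourhood of zero in $H^0(C,N)$ to $H^1(C,N)$, where
$N$ is the normal bundle~\cite{Na}.
For a curve $C$, they thus form a germ of dimension at least $\chi(N)$.

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Choose a family of lines $\ell$ over $y$ of least height and perform
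Construction~\ref{constr:model}.
Fix a point $t_0 \in \PP_1$ outside the closures of the discs and set
$F := \pi^{-1}(t_0)$.

The deformations of the curve $\sigma(\PP_1) \subseteq G$ are again
sections of $G \to \PP_1$.
They form a germ of dimension at least
$\deg(\NNN) + \operatorname{rank}(\NNN)$.
Passing through $\sigma(t_0)$ imposes $\operatorname{rank}(\NNN)$
equations.
Using Lemmas~\ref{lem:lower} and~\ref{lem:reparam}, we see that the germ
$\DDD$ of sections through this point satisfies
$$
\dim(\DDD)
\ \ge \
\deg(\NNN)
\ = \
\sum_{i=0}^m \deg(\pi_*L_i) - \deg(\KKK)
\ \ge \
\sum_{i=0}^m L_i^2 .
$$

Let $\DDD_0 \subseteq \DDD$ consist of the sections along which $e$
vanishes.
Since $e$ vanishes at $\sigma(t_0)$, its pullback to
$\DDD \times \PP_1$ is a section of the pullback of $\EEE$, twisted by
$\OOO_{\PP_1}(-t_0)$.
The cohomology of this twisted bundle along the fibers over $\DDD$
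is computed, compatibly with base change, by a complex
$$
\OOO_\DDD^{\,h^0} \ \to \ \OOO_\DDD^{\,h^1},
\qquad\qquad
h^k \ := \ h^k(\PP_1,\EEE_0(-t_0)).
$$
Thus $e$ is represented by $h^0$ holomorphic functions on $\DDD$,
and $\DDD_0$ is their zero set.
Each $g^*M_j$ is base point free, and has positive fiber degree for
$j \le c$.
So Lemma~\ref{lem:upper} applies and gives
$$
\dim(\DDD_0)
\ \ge \
\dim(\DDD) - \sum_{j=1}^c h^0(S, g^*M_j - F)
\ \ge \
\sum_{i=0}^m L_i^2 - \sum_{j=1}^c (g^*M_j)^2 .
$$

On the other hand, $\DDD_0$ has dimension zero.
Indeed, for $\sigma' \in \DDD_0$, the holomorphic map
$\kappa \circ \sigma' \colon \PP_1 \to \CCC$ is algebraic and hence
equals $\kappa_{\ell'}$ for a family of lines $\ell'$ over~$y$.
It is homotopic to $\kappa_\ell$, so $\ell'$ is of least height,
and it agrees with $\kappa_\ell$ at $t_0$.
Moreover, $\ell'$ determines $\sigma'$ near $t_0$ and thus everywhere.
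By Lemma~\ref{lem:rigid}, there are only finitely many such $\sigma'$.

For $i > m$, we have $L_i \cdot F = 0$ and hence $L_i^2 \le 0$ by the
Hodge index theorem.
For $j > c$, we have $(g^*M_j)^2 \ge 0$, as $M_j$ is nef.
Altogether,
$$
\gamma \cdot g_*[S]
\ \le \
\sum_{i=0}^m L_i^2 - \sum_{j=1}^c (g^*M_j)^2
\ \le \
\dim(\DDD_0)
\ = \
0 .
$$
Since $y$ is not constant, $S' := g(S)$ is a surface, and
$g_*[S]$ is a positive multiple of~$[S']$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We distinguish cases according to the general fiber of
$X \cap U \to Y_0$.
Proposition~\ref{prop:lines} takes care of fibers containing
enough lines, and Proposition~\ref{prop:bundle} applies to the
remaining ones.
The existence of a family of lines comes from the Tsen--Lang
theorem~\cite{La}: forms over $\CC(t)$ have a common non-trivial
zero if their degrees add up to less than the number of variables.

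\begin{lemma}
\label{lem:tsen}
Let $h_1, \ldots, h_c \in \CC(t)[x_0, \ldots, x_m]$ be forms of positive
degrees $d_1, \ldots, d_c$, where $c \le m-1$ and
$d_1^2 + \ldots + d_c^2 \le m$.
Then their common zero set contains a line defined over $\CC(t)$.
\end{lemma}

\begin{proof}
The $h_j$ have a common zero over $\CC(t)$, which we move to
$[1,0,\ldots,0]$.
Write $h_j = \sum_{k=1}^{d_j} x_0^{d_j-k} h_{jk}$ with forms
$h_{jk}$ of degree $k$ in $x_1, \ldots, x_m$.
The degrees of all the $h_{jk}$ add up to $\sum_j d_j(d_j+1)/2$.
If all $d_j$ equal one, this number is $c$, and otherwise it is less
than $\sum_j d_j^2$.
In both cases it is less than $m$.
So the $h_{jk}$ have a common non-trivial zero, which gives the line.
\end{proof}

\begin{remark}
\label{rem:surface}
For a smooth projective surface $S$ of geometric genus zero, the
signature theorem gives $2\ch_2(S) = 3(2-\rho(S))$, where $\rho$
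denotes the Picard number.
In particular, $\PP_2$ is the only 2-Fano surface.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $n := \dim(X)$.
A complete intersection as in~(ii) has second Betti number one;
for $n = 2$, note that all $d_j$ must equal one.
Its second Chern character is a positive multiple of $c_1^2$ in
cohomology.
Both properties pass to $X$.
Thus~(ii) implies~(i) and $\rho(X) = 1$.

We show that~(i) implies~(ii), using induction on $\dim(Z)$.
By Remark~\ref{rem:surface}, we may assume $n \ge 3$,
and by Lemma~\ref{lem:general} that $f$ is very general.
Perform Construction~\ref{constr:fibration}.
As $A$ is ample, we have
$$
c \ \le \ d_1 + \ldots + d_c \ \le \ m .
$$
Hence $X \cap U \to Y_0$ is surjective.
The $M_j$ are base point free and $X$ is irreducible by
Remark~\ref{rem:chern}.
So Bertini's theorem shows that $X \cap U$ is dense in $X$ and that
$Y_0$ is smooth and irreducible of dimension $n-m+c$.
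The general fiber $X_y \subseteq \PP_m$ is a smooth complete
intersection of degrees $d_1, \ldots, d_c$.
If it has dimension at least two, then evaluating $\gamma$ on a surface
in $X_y$ gives
\begin{equation}
\label{eq:squares}
d_1^2 + \ldots + d_c^2 \ \le \ m .
\end{equation}
If $X_y$ is a curve, then it is a line or a conic, and for a line
\eqref{eq:squares} holds as well.
This leaves us with four cases.

\medskip
\noindent
\emph{Case 1: $Y_0$ is a point.}
Then $X = X_y$, and~\eqref{eq:squares} yields~(ii).

\medskip
\noindent
\emph{Case 2: $Y_0$ has positive dimension, $c \le m-1$ and
\eqref{eq:squares} holds.}
Being Fano, $X$ is rationally connected~\cite{Cam,KMM}.
Projecting a rational curve through two general points of $X$ gives a
non-constant rational map $y \colon \PP_1 \dashrightarrow Y_0$.
Lemma~\ref{lem:tsen}, applied to the restrictions of
$f_1, \ldots, f_c$ to $\PP_m \times \{y(t)\}$, provides a family of
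lines over~$y$.
By Proposition~\ref{prop:lines} and Remark~\ref{rem:chern},
the manifold $X$ is not 2-Fano.
So this case does not occur.

\medskip
\noindent
In the two remaining cases, we have $d_1 + \ldots + d_c = m$ and thus
$A \cdot \lambda = 1$.
Proposition~\ref{prop:bundle} gives a projective bundle
$Z = \PP(E) \to B$.
The image $Y \subseteq B$ of $X$ is the zero scheme of
$f_{c+1}, \ldots, f_s$.
It is smooth of codimension $s-c$ by Bertini's theorem.

\medskip
\noindent
\emph{Case 3: $X_y$ is a conic.}
Let $C \subseteq Y$ be a general complete intersection curve of very
ample divisors and let $S \subseteq X$ be its preimage.
Then $S$ is a smooth surface fibered over $C$ with general fiber $\PP_1$,
so $\rho(S) \ge 2$.
Its normal bundle in $X$ is pulled back from $C$ and hence has vanishing
second Chern character.
Remark~\ref{rem:surface} gives $\ch_2(X) \cdot S = \ch_2(S) \le 0$.
So this case does not occur either.

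\medskip
\noindent
\emph{Case 4: $c = m$.}
Here $d_1 = \ldots = d_m = 1$ and $\dim(Y) = n$.
In the notation of Proposition~\ref{prop:bundle},
the sections $f_1, \ldots, f_m$ amount to a general homomorphism
$$
\psi \colon E \ \to \ E' \ := \ \OOO_B(b_1) \oplus \ldots \oplus \OOO_B(b_m),
$$
and the fibers of $X \to Y$ are the projectivized kernels of $\psi$.
By Proposition~\ref{prop:bundle}~(ii), the bundle $E^* \otimes E'$ is
globally generated.
Hence the loci $Y_2 \subseteq Y_1 \subseteq Y$ where $\psi$ has rank at
most $m-2$ and $m-1$ are empty or of pure codimension six and two,
respectively.

Suppose that $Y_1$ is not empty.
Because of $n \ge 3$, cutting it with general hyperplanes gives a
complete curve avoiding $Y_2$.
On the normalization $C$ of one of its components, $\psi$ has a kernel
bundle $K$ of rank two and a cokernel bundle $Q$ of rank one.
The surface $S := \PP(K)$ maps birationally onto its image in $X$.
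On $S$ we have $\xi^2 = -\deg(K)$, and products of classes from $B$
vanish.
Taking all degrees on $C$, we obtain
\begin{eqnarray*}
\gamma \cdot S
& = &
\sum_{i=0}^m (\xi + a_i)^2 - \sum_{j=1}^m (\xi + b_j)^2
\\
& = &
-\deg(K) + 2\deg(E) - 2\deg(E')
\\
& = &
\deg(K) - 2\deg(Q)
\\
& = &
-\deg(K^* \otimes Q).
\end{eqnarray*}
The bundle $K^* \otimes Q$ is a quotient of the pullback of
$E^* \otimes E'$ and thus has non-negative degree.
This contradicts $X$ being 2-Fano.

Consequently, $Y_1$ is empty and $X \to Y$ is an isomorphism.
By Proposition~\ref{prop:bundle}~(ii) and~(iii), the variety $Y$ is a
Fano toric complete intersection in $B$.
As $\dim(B) < \dim(Z)$, the induction hypothesis yields~(ii).
\end{proof}

\end{document}
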